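\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Power-law correlations in the critical state of activated random walk on $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the infinite-volume limits of one-dimensional activated random walk that arise from the driven-dissipative chain or from a point source. For every sleep rate, we prove that the correlation between the configuration on a half-line and the density in a block of length $r$ at distance $r$ lies between two negative powers of $r$. We also prove that the correlation between a half-line and a single site is not summable in the distance. Thus the self-organized state has no finite correlation length. Its particle count violates Donsker's invariance principle under every normalization.
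\end{abstract}

\maketitle

\section{Introduction}

A system in equilibrium becomes critical when a parameter is tuned, and the mark of the critical point is that correlations lose their characteristic length. Bak, Tang, and Wiesenfeld proposed that slowly driven, dissipative systems reach such a state with no tuning, and called this \emph{self-organized criticality} \cite{BTW}. For the abelian sandpile in two or more dimensions, power-law correlations can be computed from spanning trees \cite{MD}. Stochastic sandpiles are expected to be more universal, but there is no comparable calculation for them.

The best understood stochastic model is \emph{activated random walk} (ARW); see \cite{Rolla,LS}. Active particles on $\Z$ perform simple symmetric random walks at rate $1$. A particle that is alone falls asleep at rate $\lambda\in(0,\infty)$, and stays put until another particle arrives. We record a stable configuration as $\eta\in\{0,1\}^{\Z}$, where $1$ stands for a sleeping particle. We write $\rho=\rho_c(\lambda)\in(0,1)$ for the critical density. There are two standard ways to let the system organize itself.

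\medskip
\noindent\textbf{Driven-dissipative model.}
Particles are added to $[1,N]$ one at a time, the system is stabilized after each addition, and particles that leave $[1,N]$ are lost. Let $\pi_N$ be the stationary law.

\medskip
\noindent\textbf{Point-source model.}
Stabilize $n$ active particles placed at the origin of $\Z$. Let $\Pb_n$ be the law of the result.

\medskip
Hoffman, Johnson, and Junge proved that both models have density $\rho$ \cite{HJJ}, and Forien gave a second proof \cite{Forien}. The driven-dissipative chain has cutoff \cite{cutoff} and heavy-tailed avalanches \cite{HJJM,JJM}. Johnson, Junge, and Meisel showed that $\pi_N$ has density close to $\rho$ on all subintervals longer than a multiple of $\log N$ \cite{JJM}. Hoffman, Richey, and Son reached the scale of one site. They proved that subsequential limits of $\Pb_n$ are shift invariant and have one-site marginal $\rho$ \cite{HRS}.

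These results leave open whether the limiting state is any more correlated than a product measure of density $\rho$. Power-law correlations are listed in \cite{HRS} among the defining features expected of it. Forien \cite{Forien} singles them out as the open question on which its claim to be critical rests.

We call $\alpha$ a \emph{critical state} if it is a weak limit point either of $\pi_N$ seen from a uniformly chosen site, or of $\frac1n\sum_{m=n}^{2n-1}\Pb_m$. Such states exist by compactness. They include the microscopic limits conjectured by Levine and Silvestri \cite{LS} whenever these exist, but we assume neither uniqueness nor ergodicity. For $\eta\sim\alpha$, define
\[
S_0=0,\qquad S_x-S_{x-1}=\eta_x-\rho,\qquad \F_x=\sigma(\eta_y:y\le x).
\]
We measure correlations at distance $r$ by
\[
\Gamma(r):=\sup_{g}\ \Cov\Bigl(g,\ \frac1r\sum_{x=r+1}^{2r}\eta_x\Bigr)
=\frac1r\,\E\bigl|\E(S_{2r}-S_r\mid\F_0)\bigr|,
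\]
where $g$ ranges over $\F_0$-measurable functions with $|g|\le1$.

\begin{theorem}\label{thm:main}
For every $\lambda\in(0,\infty)$ there are $C,K<\infty$ such that every critical state satisfies
\begin{equation}\label{eq:two}
r^{-K}\le\Gamma(r)\le C\,r^{-1/16}\qquad\text{for all }r\ge2.
\end{equation}
Moreover,
\begin{equation}\label{eq:sum}
\sum_{k\ge0}2^k\,\Gamma(2^k)=\infty.
\end{equation}
\end{theorem}

By \eqref{eq:sum}, $\Gamma(r)\ge r^{-1-\varepsilon}$ for infinitely many $r$, for each $\varepsilon>0$. The lower bounds pass to single sites. Indeed, $\Gamma_1(r):=\E|\E(\eta_r-\rho\mid\F_0)|$ is nonincreasing and is at least $\Gamma(r)$. Hence
\[
\Gamma_1(r)\ge r^{-K}\quad\text{for all }r\ge2,\qquad\text{and}\qquad\sum_r\Gamma_1(r)=\infty.
\]
So the critical state is long-range dependent. This is also visible in the fluctuations of the particle count, and in correlations between finitely many sites.

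\begin{theorem}\label{thm:clt}
Let $\alpha$ be a critical state.
\begin{enumerate}
\item There are no normalizations $A_n\to\infty$, deterministic or random, for which $(S_{\lfloor ns\rfloor}/A_n)_{s\ge0}$ converges in law to Brownian motion.
\item For some $k\ge2$ and $a<\infty$, the truncated correlation function (joint cumulant) of $\eta_{x_1},\dots,\eta_{x_k}$ is not $O\bigl((1+\max_{i,j}|x_i-x_j|)^{-a}\bigr)$.
\end{enumerate}
\end{theorem}

These theorems do not give the asymptotics of $\Cov(\eta_0,\eta_r)$. The upper bound in \eqref{eq:two} concerns block densities, and the lower bounds involve more than two sites. Section~\ref{sec:future} describes what remains.

\subsection{Outline and Overview}
The lower bounds are the main part of the work. If $\Gamma$ were small, then $S$ would be close to a martingale, and at a suitable scale it would look like Brownian motion. We show that this is incompatible with the least action principle.

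Up to noise, $S$ is the slope of the odometer. A stretch on which $S$ decreases steadily is therefore a concave cap of the odometer. At the same time, the odometer is the lowest stable path through the instruction stacks. Suppose that $S$ is Brownian. Then a cap of length $t$, in suitable units, occurs with probability at least $e^{-Ct\log^2t}$. But beneath the cap there is room for $t^2$ independent attempts to build a lower stable path, and each succeeds with probability at least $1/2$. The cap survives with probability at most $2^{-t^2}$, which is a contradiction.

Section~\ref{sec:setup} sets up these paths. The stacks seen from the odometer are biased, and Section~\ref{sec:transfer} shows that the bias costs only a bounded amount of entropy per block. Section~\ref{sec:brown} carries out the argument above. Section~\ref{sec:upper} proves the upper bound, and Section~\ref{sec:complete} supplies the martingale approximations.

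Several ingredients come from earlier work. Viewing stable odometers as directed paths is the idea behind the layer percolation of \cite{HJJ}, and the variable $G_L$ of Section~\ref{sec:upper} is a version of its superadditive maximum. Summing over the possible flows into a block is the method of \cite{JJM}, used also in \cite{HRS}; Proposition~\ref{prop:transfer} is a coarse-grained form of it with no polynomial loss. The concentration argument is modelled on Kesten's for first-passage percolation \cite{Kesten}. The martingale approximations follow Gordin \cite{Gordin}, and Lemma~\ref{lem:cob} is a rigidity argument in the style of Ghosh and Peres \cite{GP}.

\section{ARW Setup}\label{sec:setup}

We use the site-wise construction, in which each site has an independent stack of left, right, and sleep instructions \cite{Rolla}. Put $p=\lambda/(1+\lambda)$. Intervals are intervals of integers, and constants $c,C$ depend at most on $\lambda$.

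\medskip
\noindent\textbf{Stacks.}
After $l$ left jumps and $r$ right jumps from $x$, the stack at $x$ is in \emph{state} $(l,r)$. We call $l$ the \emph{height}. Let $R_x(l)$ be the number of right jumps before the $l$th left jump, with $R_x(0)=0$. The possible states are the pairs with
\[
R_x(l)\le r\le R_x(l+1).
\]
They are totally ordered, and both coordinates are monotone in this order. Set $m_x(l,r)=1$ if the first instruction read in state $(l,r)$ is a sleep instruction, and $m_x(l,r)=0$ otherwise.

The increment $R_x(l+1)-R_x(l)$ and the marks $m_x(l,\cdot)$ form the $l$th \emph{layer} of the stack. Layers are i.i.d. The increments are geometric on $\{0,1,\dots\}$ with mean $1$ and variance $2$, and given the increments the marks are i.i.d.\ Bernoulli$(p)$. We extend each stack by i.i.d.\ layers to all $l\in\Z$.

\medskip
\noindent\textbf{Barriers.}
A \emph{path} on $[a,b]$ consists of a state $(l_x,r_x)$ at each $x\in[a,b]$, together with integer boundary values $r_{a-1}$ and $l_{b+1}$. Given a \emph{profile} $\sigma:[a,b]\to\Z$, the \emph{fluxes} and the \emph{word} of the path are
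\[
s_x=l_{x+1}-r_x,\qquad w_x=\sigma_x+s_x-s_{x-1}.
\]
Thus $w_x$ is the number of particles left at $x$ if we start from $\sigma$ and perform these jumps. The path is a \emph{$\sigma$-barrier} if $w_x\le m_x(l_x,r_x)$ for all $x\in[a,b]$. Negative $w_x$ are allowed. When boundary values are not specified, the conditions at $a$ and $b$ can always be met by choosing them.

Lowering the states at $x\pm1$ decreases $w_x$. This gives the following \emph{gluing rule}. Suppose that barriers are given on overlapping intervals covering $[a,b]$. Suppose also that at each endpoint of one of these intervals, other than $a$ and $b$, some other barrier is strictly lower. Then their pointwise minimum is a barrier on $[a,b]$.

A barrier is \emph{taut} if no barrier on a subinterval has strictly greater height at both ends of the subinterval and strictly smaller height somewhere inside.

\begin{lemma}\label{lem:least}
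Let $a,b\ge0$, and stabilize $\one_{[1,N]}+a\delta_1+b\delta_N$ in $[1,N]$. The final states of the stacks form the least $\one$-barrier with $r_0=a$ and $l_{N+1}=b$. This barrier is taut. Its word is the final configuration, which has law $\pi_N$.
\end{lemma}

\begin{proof}
A particle can remain at a site only if it has read a sleep instruction there since the last jump, so the final states form a barrier. The law is $\pi_N$ by \cite[Theorem 2.1]{LL} and stationarity.

Let $v$ be any $\one$-barrier with these boundary values. Its fluxes are nonincreasing, because $w_x\le1$. If $x$ were the first site with $l_x<0$, then $s_{x-1}<0$. A state of negative height has $r\le0$, so all later heights would be negative, including $l_{N+1}=b$. Hence $v$ is nonnegative.

Now the usual least action argument applies. Until a legal toppling sequence passes $v$ somewhere, a site $x$ in state $v_x$ holds at most $m_x(v_x)$ particles. It is either empty, or its only particle falls asleep and is not woken. So $v$ is never passed. Tautness follows from minimality and the gluing rule.
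\end{proof}

\medskip
\noindent\textbf{Lines and frames.}
The \emph{line} from height $z_a$ with integer fluxes $\varphi_x$ is defined by
\[
z_{x+1}=R_x(z_x)+\varphi_x.
\]
To pass to the \emph{frame} of this line, replace each state $(l,r)$ at $x$ by $(l-z_x,\,r-R_x(z_x))$, and adjust the boundary values so that all fluxes $s_x$ become $s_x-\varphi_x$. Lines are taken to lines. A $\sigma$-barrier becomes a barrier with the same word for the profile $\sigma_x+\varphi_x-\varphi_{x-1}$, and tautness is preserved.

Suppose that $z_a$ and $\varphi$ are determined by the stacks to the left of $a$. Since $z_x$ then depends only on stacks to the left of $x$, the stacks in the new frame have the original law and are independent of those to the left of $a$. We use this repeatedly.

\begin{lemma}\label{lem:lines}
Consider a line $z$ with deterministic starting height and fluxes, run for $L$ steps from site $a$.
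\begin{enumerate}
\item[(a)] A path with $l_a\ge z_a$ and $s_x\ge\varphi_x$ for all $x$ has $l_x\ge z_x$ for all $x$. The same holds with $<$ in place of $\ge$ throughout.
\item[(b)] Let $H\ge L$ and $H\ge|z_a|+L\max_x|\varphi_x|$. Put $D=\max_x|z_x-z_a-\sum_{y=a}^{x-1}\varphi_y|$. Then $\|D\|_2\le C\sqrt{LH}$, and
\[
\Pb(D\ge\nu)\le2e^{-c\nu^2/(LH)}\qquad\text{for }0<\nu\le H.
\]
\item[(c)] Let $z^0,z^1,\dots$ be lines with the same fluxes and with increasing, equally spaced starting heights. For a fixed profile, the events
\[
\{\text{some barrier has }z^k_x\le l_x<z^{k+1}_x\text{ at every site}\},\qquad k\ge0,
\]
are independent and equally likely.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows by induction from $R_x(l_x)+s_x\le l_{x+1}\le R_x(l_x+1)+s_x$.

For (b), note that given the stacks to the left of $x$, the variable $R_x(z_x)-z_x$ is, up to sign, a sum of $|z_x|$ centered geometric variables. Doob's inequality gives $\E D^2\le8L(H+\E D)$, and hence the first bound. For the second, use the exponential martingale stopped when the deviation reaches $\nu$. Before that time $|z_x|\le2H$.

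For (c), the $k$th event, seen in the frame of $z^k$, is a fixed function of the layers of nonnegative index. Both this event and the line $z^{k+1}$ are determined by the layers between $z^k$ and $z^{k+1}$. Given those, the layers from $z^{k+1}$ upward are i.i.d.
\end{proof}

\subsection{Properties of critical states}
We use only the following facts about $\alpha$.

\begin{lemma}\label{lem:states}
Every critical state $\alpha$ is shift invariant and has these properties.
\begin{enumerate}
\item[(P1)] Along a sequence $N\to\infty$ there are laws $\mu_N$ on $\{0,1\}^N$ which, seen from a uniform site, converge to $\alpha$, and which satisfy
\[
\mu_N(A)\le e^{o(N)}\pi_N(A)+o(1)\qquad\text{uniformly in }A.
\]
\item[(P2)] If $A\subset\{\eta_x=0\}$, then $\alpha(A+\delta_x)\ge p\,\alpha(A)$.
\item[(P3)] $\E\eta_0=\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the driven-dissipative case, (P1) holds with $\mu_N=\pi_N$.

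In the point-source case, let $N=\lfloor n^{1/4}\rfloor$ and let $\mu_N$ be the restriction of $\frac1n\sum_{m=n}^{2n-1}\Pb_m$ to $[1,N]$. We use two results of \cite{HRS}. First, $\Pb_m$ is within $Cm^{-1/2}$ of its unit shift in total variation (proof of Proposition 1.2 there). So averaging over $N$ shifts does not change the limit. Second, with probability $1-o(1)$ the configuration on $[1,N]$ is the stabilization of $\one_{[1,N]}+a\delta_1+b\delta_N$, in one set of fresh stacks, for some $a,b\le m^5$ (proofs of Lemmas 4.1 and 4.2 there). Lemma~\ref{lem:least} and a union bound over $a,b$ give (P1). Shift invariance follows from (P1).

A particle added at an empty site falls asleep at once with probability $p$. Hence $\pi_N(A+\delta_x)\ge p\,\pi_N(A)$ and $\Pb_{m+1}(A+\delta_0)\ge p\,\Pb_m(A)$, where $A$ requires the site in question to be empty. Passing to the limit and using shift invariance gives (P2).

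Finally, by \cite[Section 8]{HJJ} (see also \cite[equation (1)]{JJM}), for every $\varepsilon>0$ there are $c_\varepsilon,C_\varepsilon>0$ with
\begin{equation}\label{eq:HJJ}
\pi_N\Bigl(\Bigl|\sum_{x=1}^N\eta_x-\rho N\Bigr|\ge\varepsilon N\Bigr)\le C_\varepsilon e^{-c_\varepsilon N}.
\end{equation}
Together with (P1), this gives (P3).
\end{proof}

\section{Comparing a critical state with fresh stacks}\label{sec:transfer}

For $w\in\{0,1\}^L$, put $S_x(w)=\sum_{y\le x}(w_y-\rho)$. Let $T(w)$ be the least element of $\{1,2,4,\dots\}$ that is at least $\max_{0\le x,y\le L}|S_x(w)-S_y(w)|$. Then $T(w)\le2L$, and $T$ does not increase on passing to a subword. For a critical state define
\[
f(L)=\E\log_2T(\eta_{[1,L]}),\qquad \delta(L)=f(2L)-f(L)\in[0,\log_24L].
\]
Since $|a-b|=2\max(a,b)-a-b$, we have
\begin{equation}\label{eq:adj}
\E\bigl|\log_2T(\eta_{[1,L]})-\log_2T(\eta_{[L+1,2L]})\bigr|\le2\delta(L).
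\end{equation}
Call $L$ \emph{regular} if $\delta(L)\le20$.

\begin{lemma}\label{lem:reg}
Let $M$ be a power of two and let $J\ge\max(1,\log_2n_0,10\log_2M)$. For at least half of the integers $j\in[J,2J-1]$, both $2^jn_0$ and $2^jMn_0$ are regular.
\end{lemma}

\begin{proof}
The sum of $\delta(2^jn_0)$ over these $j$ is at most $f(2^{2J}n_0)\le4J$. So the first condition fails for at most $J/5$ values of $j$, and the second for at most $J/5+\log_2M$.
\end{proof}

Let $\sigma^*_x=\lfloor\rho x\rfloor-\lfloor\rho(x-1)\rfloor$ be the flat profile of critical density. A \emph{$T$-piece} of length $L$ is a taut $\sigma^*$-barrier on $[1,L]$ such that
\[
0\le l_1<LT,\qquad 0\le s_0<T,\qquad w\in\{0,1\}^L,\qquad T(w)=T.
\]
Its fluxes are $s_x=s_0+S_x(w)+\rho x-\lfloor\rho x\rfloor$, and so they lie in $[-T,2T-1]$. By Lemma~\ref{lem:lines}(a), it stays between the line from $0$ with flux $-T$ and the line from $LT$ with flux $2T$. We call the region between these lines the \emph{cone}. By Lemma~\ref{lem:lines}(b), the width $\Delta$ of the cone at site $L+1$ satisfies $\|\Delta\|_2\le CLT$.

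\begin{prop}\label{prop:transfer}
There is a universal constant $C_0$ with the following property. Let $\cE\subset\{0,1\}^L$ and $q\in(0,1)$. Suppose that for every $T$,
\[
\Pb(\text{some $T$-piece has its word in }\cE)\le q.
\]
Then every critical state satisfies
\[
\alpha\bigl(\eta_{[1,L]}\in\cE\bigr)\le\frac{C_0\,(1+\delta(L))}{\log(1/q)}.
\]
\end{prop}

\begin{proof}
Let $u$ be the barrier that stabilizes $\one_{[1,N]}$. Fix an offset $o\in[0,L-1]$, and divide the sites after $o$ into $k=\lfloor(N-o)/L\rfloor$ blocks of length $L$.

A \emph{code} for the block $[x_0+1,x_0+L]$ is a triple $(T,y,j)$, where $T$ is a power of two, $y\in LT\Z$ and $j\in T\Z$. Its frame is that of the line from height $y$ with fluxes $\varphi_{x_0+x}=j-x+\lfloor\rho x\rfloor$. In this frame the profile $\one$ becomes $\sigma^*$.

The \emph{true code} of a block is obtained by taking $T$ from the word of $u$ on the block, and rounding $l_{x_0+1}$ and $s_{x_0}$ down to $y$ and $j$. In the frame of the true code, $u$ is a $T$-piece.

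Say that $(T',y',j')$ may \emph{follow} $(T,y,j)$ if two conditions hold. The interval $[y',y'+LT')$ must meet the cone of $(T,y,j)$ at the first site of the next block, and $[j',j'+T')$ must meet $\varphi_{x_0+L}+[-T,2T-1]$. The true codes follow one another. For a given $T'$, the number of codes that may follow $(T,y,j)$ is at most
\begin{equation}\label{eq:count}
\Bigl(2+\frac{\Delta}{LT'}\Bigr)\Bigl(2+\frac{3T}{T'}\Bigr)
\le C\Bigl(1+\frac{\Delta}{LT}\Bigr)\,4^{|\log_2(T'/T)|}.
\end{equation}

For the first block, note that $s_0=l_1\in[0,N]$ is the number of particles lost at the left. For each value of $l_1$, Lemma~\ref{lem:lines}(a) confines $u$ on the first $o$ sites between two lines, whose expected distance is bounded in terms of $L$. So the first true code belongs to a list that is determined by the stacks on $[1,o]$ and has expected size $O_L(N)$.

Sum over all sequences of codes that start in this list and follow one another:
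\[
\Sigma=\sum\ \prod_{i=1}^{k-1}8^{-|\log_2(T_{i+1}/T_i)|}\ \prod_{i=1}^k\bigl(1+q^{-1/2}\one_{F_i}\bigr).
\]
Here $F_i$ is the event that the frame of the $i$th code contains a $T_i$-piece with word in $\cE$. Given the stacks to the left of block $i$, the stacks in that frame are fresh. By Cauchy--Schwarz,
\[
\E\Bigl[\Bigl(1+\frac{\Delta}{LT_i}\Bigr)\bigl(1+q^{-1/2}\one_{F_i}\bigr)\Bigr]\le C.
\]
Using \eqref{eq:count} and summing out the blocks from right to left, we get $\E\Sigma\le O_L(N)\,C^k$.

Now keep only the term of the true codes and apply Markov's inequality. Outside a set of configurations of $\pi_N$-measure $O_L(N)e^{-k}$,
\[
\tfrac12\log(1/q)\,\#\{i:\text{the word on block $i$ is in }\cE\}
\le Ck+\log8\sum_{i<k}\Bigl|\log_2\frac{T_{i+1}}{T_i}\Bigr|.
\]
For fixed $L$, (P1) shows that the exceptional set has $\mu_N$-measure $o(1)$. Divide by $k$, take expectations under $\mu_N$, average over the offset, and let $N\to\infty$. The result follows from \eqref{eq:adj}.
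\end{proof}

\section{Excluding Brownian fluctuations}\label{sec:brown}

The goal of this section is the following statement.

\begin{prop}\label{prop:brown}
There is a power of two $M$ for which the following is impossible. We have critical states $\alpha_k$, even integers $n_k$ such that $n_k$ and $Mn_k$ are regular for $\alpha_k$, and random variables $A_k\to\infty$ in probability, such that under $\alpha_k$ the process $(S_{\lfloor n_ks\rfloor}/A_k)_{0\le s\le M}$ converges in law to standard Brownian motion.
\end{prop}

Fix $q_0\in(0,1)$ with $21C_0/\log(1/q_0)\le1/20$. Call $T$ \emph{good for $n$} if a $T$-piece of length $n$ exists with probability at least $q_0$. Applying Proposition~\ref{prop:transfer} to the words whose value of $T$ is not good gives
\begin{equation}\label{eq:good}
\alpha\bigl(T(\eta_{[1,n]})\text{ is good for }n\bigr)\ge0.95\qquad\text{for regular }n.
\end{equation}

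Let $t$ be a large integer, to be fixed below. Let $h$ be the least multiple of $8$ with $2t(1-q_0/2)^{h/8}\le1/4$. Put
\[
\kappa=200h,\qquad M=2^{\lceil t^{3/2}\rceil}.
\]
Note that $h=O(\log t)$.

In this section $n$ is even and $T$ is good for $n$. We use \emph{macroscopic units}: positions are divided by $n$, heights by $nT$, and fluxes by $T$. The symbol $o(1)$ refers to $T\to\infty$ with $t$ fixed, uniformly in $n$. Since $T\le2n$, this also forces $n\to\infty$.

All lines below have macroscopic length, starting height, and flux bounded in terms of $t$, and their number is bounded in terms of $t$. By Lemma~\ref{lem:lines}(b), each of them follows the integral of its flux up to a macroscopic error of order $T^{-1/2}$. So these errors are all $o(1)$ with probability $1-o(1)$. All barriers are for the profile $\sigma^*$.

\begin{lemma}\label{lem:parabola}
Let $I\subset[0,M]$ be a macroscopic interval of length $t$ with integer endpoints. Let $g$ be a quadratic with $g''=-24h$ and with coefficients bounded in terms of $t$. With probability at least $1-2^{-t^2}-o(1)$, there is a barrier on $I$ whose height stays between $g-3h$ and $g+7ht^2$.
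\end{lemma}

\begin{proof}
\emph{Step 1: straight tubes.}
With probability $1-o(1)$, the cone of length $n$ lies between heights $-2$ and $4$. So with probability $q_0-o(1)$ there is a barrier on $[0,1]$ between these heights. Apply this in the frame of the zero-flux line from height $3$. For large $T$ we find, with probability at least $q_0/2$, a barrier between the zero-flux lines from $0$ and from $8$. By Lemma~\ref{lem:lines}(c), there is a barrier between the zero-flux lines from $0$ and from $h$, except with probability $(1-q_0/2)^{h/8}$.

Let $a$ be an affine function on a unit interval whose first site is $x_0+1$. Consider the line that starts at macroscopic height $a-h/2$, up to rounding, and has fluxes
\[
\lfloor a'T\rfloor+\lfloor\rho(x-x_0)\rfloor+\lfloor\rho x_0\rfloor-\lfloor\rho x\rfloor.
\]
These fluxes are within $3$ of $a'T$. In the frame of this line the profile is $\sigma^*_{x-x_0}$, so the previous paragraph applies. Hence there is a barrier within distance $h$ of $a$, except with probability $(1-q_0/2)^{h/8}+o(1)$.

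\emph{Step 2: one curved tube.}
Translate coordinates so that $I=[0,t]$. For $1\le i\le2t-1$, let $a_i$ be the tangent to $g$ at $i/2$, restricted to $[(i-1)/2,(i+1)/2]$. On this interval $g\le a_i\le g+3h$. By Step 1 and the choice of $h$, with probability at least $3/4-o(1)$ every $a_i$ has a barrier within distance $h$.

At an endpoint of the $i$th interval other than $0$ and $t$, the neighboring tangent is lower than $a_i$ by $3h$. The neighboring barrier is therefore strictly lower there. The gluing rule gives a barrier on $I$ between $g-h$ and $g+4h$.

\emph{Step 3: many curved tubes.}
For $0\le k\le t^2$, let $z^k$ be the line from height $g(0)-2h+7hk$ with fluxes $\lfloor Tg'(x/n)\rfloor$. We round so that the starting heights are equally spaced. By Step 2, for large $T$ there is a barrier between $z^0$ and $z^1$ with probability at least $1/2$. By Lemma~\ref{lem:lines}(c), there is a barrier between $z^0$ and $z^{t^2}$ except with probability $2^{-t^2}$. With probability $1-o(1)$, these two lines lie between $g-3h$ and $g+7ht^2$.
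\end{proof}

Given $n$ and a threshold $T_0$, let $\cE$ be the set of $w\in\{0,1\}^{Mn}$ for which there are a value $T\ge T_0$ that is good for $n$, and an integer $i\in[0,M-t]$, such that
\begin{equation}\label{eq:cap}
T\le T(w)\le MT,\qquad
\Bigl|S_{in+x}(w)-S_{in}(w)+\frac{\kappa Tx}{n}\Bigr|\le T\quad\text{for }0\le x\le tn.
\end{equation}

\begin{lemma}\label{lem:cap}
If $t$ is large enough, and $T_0$ is large enough in terms of $t$, then $\alpha(\eta_{[1,Mn]}\in\cE)\le1/20$ whenever $Mn$ is regular.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:transfer}, it suffices to show that for each $T'$, a $T'$-piece of length $Mn$ with word in $\cE$ exists with probability at most $q_0$.

Suppose there is such a piece, with $T$ and $i$ as in \eqref{eq:cap}, and use the macroscopic units of $n$ and $T$. Let $y$ and $j$ be the integer parts of its height and flux at the start of $I=[i,i+t]$. Then $|j|\le2M+1$. Off an event of probability $o(1)$, the cone gives $|y|\le4M^2+1$. So there are at most $100M^5$ choices of $(T,i,y,j)$. Fix one, and translate coordinates so that $I=[0,t]$.

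By \eqref{eq:cap}, the flux of the piece at position $s$ lies in $[j-\kappa s-2,\ j-\kappa s+3)$. Put
\[
Q(s)=y+js-\kappa s^2/2.
\]
Lemma~\ref{lem:lines}(a) confines the piece between two lines. Off an event of probability $o(1)$, its height is therefore within $3t+2\le ht^2$ of $Q$ on all of $I$. Now set
\[
g(s)=Q(s)-88h\,s(t-s)+5ht^2,
\]
so that $g''=-200h+176h=-24h$. Except with probability $2^{-t^2}+o(1)$, Lemma~\ref{lem:parabola} provides a barrier on $I$. At both ends of $I$, its height is at least
\[
Q+5ht^2-3h-o(1)>Q+ht^2.
\]
At the midpoint, its height is at most
\[
Q-22ht^2+12ht^2<Q-ht^2.
\]
This barrier shows that the piece is not taut, a contradiction.

The probability in question is thus at most $100M^52^{-t^2}+o(1)$. Since $\log M=O(t^{3/2})$, it is less than $q_0$ for large $t$ and $T_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:brown}]
Let $B$ be standard Brownian motion and let $\beta\in[1/10,20]$. By the Cameron--Martin formula,
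\[
\Pb\Bigl(\sup_{s\le t}|B_s+\kappa\beta s|<\beta/2\Bigr)\ge e^{-C\kappa^2t}\ge e^{-Ct\log^2t}.
\]
The interval $[0,M]$ contains $\lfloor M/t\rfloor$ disjoint stretches of length $t$, and $\log M\gg t\log^2t$. Take a union bound over a net of values of $\beta$ with spacing $1/(100\kappa t)$. For large $t$ we conclude that, with probability at least $0.9$, all of the following hold.
\begin{itemize}
\item For every $\beta\in[1/10,20]$ there is an integer $i\in[0,M-t]$ with
\[
\sup_{s\le t}|B_{i+s}-B_i+\kappa\beta s|<0.9\,\beta.
\]
\item The oscillation of $B$ on $[0,1]$ lies in $(1/10,10)$.
\item The oscillation of $B$ on $[0,M]$ is less than $M/20$.
\end{itemize}
These conditions define an open set of functions in the uniform topology. Fix $t$ so large that this bound and Lemma~\ref{lem:cap} both hold, and then fix $T_0$.

Suppose that a sequence as in the proposition exists. Write $n=n_k$, and take $T=T(\eta_{[1,n]})$ and $\beta=T/A_k$. With probability at least $0.9-o(1)$, the rescaled process satisfies the three conditions and $A_k\ge10T_0$. In that case $\beta\in[1/10,20]$ and $T\ge T_0$. Moreover $T\le T(\eta_{[1,Mn]})\le MA_k/10\le MT$, so \eqref{eq:cap} holds. By \eqref{eq:good},
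\[
\alpha_k(\eta_{[1,Mn]}\in\cE)\ge0.85-o(1).
\]
This contradicts Lemma~\ref{lem:cap}.
\end{proof}

\section{Block averages}\label{sec:upper}

We now prove the upper bound in \eqref{eq:two}. A \emph{cell} at site $x+1$ is a pair $(l_{x+1},s_x)$. Let $G_L$ be the maximum of $\sum_{x\le L}w_x$ over all barriers on $[1,L]$ that start from a given cell. By a change of frame, the law of $G_L$ depends neither on the cell nor on the profile. We have $0\le G_L\le L$.

\begin{lemma}\label{lem:mean}
$\E G_L\le\rho L$.
\end{lemma}

\begin{proof}
Suppose not. Concatenate optimal barriers of length $L$, each starting from the cell where the last one ended. By the law of large numbers, there is $\varepsilon>0$ with $\Pb(G_N\ge(\rho+\varepsilon)N)\to1$ along multiples $N$ of $L$.

Use the profile $\one$ and the cell $l_1=s_0=N$, so that $r_0=0$. An optimal barrier has $\sum_{y\le x}w_y\ge-(N-x)$, and hence all its fluxes lie in $[0,N]$. So $b=l_{N+1}$ is nonnegative. By Lemma~\ref{lem:lines}(a) and Markov's inequality, $b\le N^3$ with probability $1-o(1)$.

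The sum of the word is $N+b-l_1-r_N$. The least barrier with the same boundary values therefore has at least as large a sum. By Lemma~\ref{lem:least} and a union bound over $b$,
\[
\Pb\bigl(G_N\ge(\rho+\varepsilon)N\bigr)\le(N^3+1)\,\pi_N\Bigl(\sum_x\eta_x\ge(\rho+\varepsilon)N\Bigr)+o(1).
\]
This tends to $0$ by \eqref{eq:HJJ}, a contradiction.
\end{proof}

\begin{lemma}\label{lem:conc}
$\Pb\bigl(G_L\ge\rho L+L^{14/15}\bigr)\le Ce^{-cL^{1/15}}$.
\end{lemma}

\begin{proof}
Use the profile $0$ and the cell $(0,0)$, so that $G_L$ is the largest possible final flux $s_L$. Assume that $L$ is large, and put
\[
\varepsilon=\tfrac1{15},\qquad b=\lfloor L^{2/3}\rfloor,\qquad\nu=\lceil L^{1+\varepsilon}\sqrt b\,\rceil.
\]
We reveal the stacks from left to right in slabs of $b$ sites and bound the increments of the Doob martingale of $G_L$.

Fluxes increase by at most $1$ per site, and $G_L\ge0$. So an optimal barrier has all its fluxes in $[-L,L]$. Call a barrier \emph{relevant} if it has this property. By Lemma~\ref{lem:lines}, all relevant barriers have heights in $[-3L^2,3L^2]$, except with probability $Ce^{-cL}$.

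For a set $A$ of cells at a given site, let $V(A)$ be the expected largest final flux of a barrier starting in $A$. Then $V$ is monotone in $A$. It does not decrease when the fluxes of cells are raised. By a change of frame,
\begin{equation}\label{eq:tilt}
V\bigl(A+(y,j)\bigr)=V(A)+j.
\end{equation}
The Doob martingale equals $V$ of the set of cells reached so far. It does not matter whether we use all barriers or only the relevant ones to define this set.

Call a slab \emph{typical} if the following hold for every starting height $|l|\le3L^2+1$ and every $|j|\le2L$.
\begin{enumerate}
\item[(i)] The line from $l$ with constant flux $j$ ends within $\nu$ of $l+bj$.
\item[(ii)] Let $e(j,k)$ be the final height of the line from $l$ with flux $j$ for $k$ steps and flux $j-1$ afterwards. Then $0\le e(j,k+1)-e(j,k)\le bL^\varepsilon$ for $0\le k<b$.
\end{enumerate}
The difference in (ii) is the size of a critical geometric Galton--Watson process after fewer than $b$ generations. It exceeds $bL^\varepsilon$ with probability at most $Ce^{-cL^\varepsilon}$. Together with Lemma~\ref{lem:lines}(b) and a union bound, this shows that a slab is typical except with probability $Ce^{-cL^\varepsilon}$.

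Fix the stacks before a slab, and suppose that the relevant barriers enter it with heights in $[-3L^2,3L^2]$. Consider two typical realizations $\omega'$ and $\omega''$ of the slab. Suppose that in $\omega'$ a relevant barrier goes from the cell $(l,s)$ to the cell $(l',s')$. Its fluxes in the slab lie in $[s'-b,s+b]$. So by (i) and Lemma~\ref{lem:lines}(a),
\[
l+b(s'-b)-\nu\le l'\le l+1+b(s+b+1)+\nu.
\]
Put $y_0=b(b+1)+1+2\nu$, and let $j_0$ be the least integer with $bj_0>b^2+2\nu+y_0$. Then $j_0=O(L^{2/3+\varepsilon})$.

In $\omega''$, the line from $l$ with flux $s$ ends at or above $l'-y_0$, and the line with flux $s'-j_0$ ends below $l'-y_0$. Interpolate between these two lines through the lines in (ii). One of them ends in $[l'-y_0,\ l'-y_0+bL^\varepsilon]$. Reduce its last flux so that it ends exactly at $l'-y_0$. The resulting path uses the states $(z_x,R_x(z_x))$ and has nonincreasing fluxes that are at most $s$. It is therefore a barrier from $(l,s)$, whatever the marks are. Its final flux is at least $s'-D$, where
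\[
D:=j_0+\lceil bL^\varepsilon\rceil=O(L^{2/3+\varepsilon}).
\]

Since $y_0$ and $D$ do not depend on the barrier, \eqref{eq:tilt} shows that the values of the martingale after $\omega'$ and after $\omega''$ differ by at most $D$. As $G_L\in[0,L]$, the martingale increment over a typical slab is at most $2D$ in absolute value, and the conditional second moment of the increment is at most $5D^2$. The last slab, which may be shorter, changes the martingale by at most $b\le D$.

Truncate the increments from above at $2D$, and set them to zero once the height bound fails. This gives a supermartingale that agrees with the centered Doob martingale except with probability $Ce^{-cL^\varepsilon}$. The sum of its conditional second moments is $O(D^2L/b)=O(L^{27/15})$. Freedman's inequality \cite{Freedman} bounds the probability that it exceeds $L^{14/15}$ by $e^{-cL^{1/15}}$. Now apply Lemma~\ref{lem:mean}.
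\end{proof}

\begin{prop}\label{prop:upper}
For every critical state and every $L\ge2$, we have $\E|S_L|\le CL^{14/15}\log L$. In particular, $\Gamma(L)\le CL^{-1/16}$.
\end{prop}

\begin{proof}
A $T$-piece of length $L$ starts from one of at most $4L^3$ cells. By Lemma~\ref{lem:conc}, Proposition~\ref{prop:transfer} applies for large $L$ to $\cE=\{w:S_L(w)\ge L^{14/15}\}$ with $q=e^{-cL^{1/15}}$. Since $\delta(L)\le\log_24L$,
\[
\alpha(S_L\ge L^{14/15})\le CL^{-1/15}\log L.
\]
By (P3), $\E|S_L|=2\E S_L^+$, and the first claim follows. Finally, $\Gamma(L)\le\E|S_L|/L$.
\end{proof}

\section{Completing the Proof}\label{sec:complete}

Write $\xi_x=\eta_x-\rho$, and let $\theta$ be the shift $(\theta\eta)_x=\eta_{x+1}$. By shift invariance and the tower property,
\begin{equation}\label{eq:tower}
\bigl\|\E(S_{a+r}-S_a\mid\F_0)\bigr\|_1\le r\,\Gamma(r)\qquad\text{for all }a\ge r.
\end{equation}
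We use the martingale invariance principle \cite{DR} in the following form. Suppose that an array of martingale differences satisfies the conditional Lindeberg condition, and that its conditional variances summed up to time $s$ converge in probability to $s$, for every $s$. Then its partial sum process converges to Brownian motion. Throughout, $M$ is the constant of Proposition~\ref{prop:brown}.

\subsection{The lower bound at every distance}

\begin{proof}[Proof of the lower bound in \eqref{eq:two}]
Suppose that no $K$ works. Then there is a sequence of critical states, integers $r\ge2$, and numbers $K\to\infty$ with $\Gamma(r)\le r^{-K}$. All limits are taken along this sequence. Put
\[
m=r^{\lfloor K^{1/4}\rfloor},\qquad J=\lfloor(K/5)\log_2r\rfloor,
\]
and note that $\log(mr)=o(J)$.

\emph{Step 1: a martingale.}
Define
\[
X_i=S_{ir}-S_{(i-1)r},\qquad Z_i=\E(X_{i+1}\mid\F_{ir}),\qquad e_i=\E(Z_i\mid\F_{(i-1)r}).
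\]
All three are bounded by $r$, and $\|e_i\|_1\le r^{1-K}$ by \eqref{eq:tower}. The variables $d_i=X_i-Z_{i-1}+Z_i-e_i$ are stationary martingale differences for $(\F_{ir})$, bounded by $4r$. With $W_j=d_1+\dots+d_j$, we have
\begin{equation}\label{eq:dec}
S_{jr}=W_j+Z_0-Z_j+\sum_{i=1}^je_i.
\end{equation}
Group the differences in runs of $4m$ by setting
\[
D_i=\sum_{k=4m(i-1)+1}^{4mi}d_k,\qquad v_i=\E\bigl(D_i^2\mid\F_{4mr(i-1)}\bigr)\le64mr^2.
\]

\emph{Step 2: the conditional variance does not vanish.}
We claim that $\Pb(v_1\ge c_1)\to1$ for some constant $c_1>0$. Consider
\[
X=\frac1m\sum_{j=3m+1}^{4m}S_{jr}-\frac1m\sum_{j=1}^mS_{jr}.
\]
Inserting a particle at a site $x$ with $2mr<x\le(2m+1)r$ increases $X$ by exactly $1$, and does not affect events in $\F_0$. So (P2) gives
\[
\Pb(\eta_x=0\mid\F_0)\le(1+1/p)\,\Pb\bigl(|X|\ge\tfrac12\mid\F_0\bigr).
\]
Averaged over these $x$, the left side converges in $L^1$ to $1-\rho>0$, by \eqref{eq:tower}.

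Let $X^*$ be defined like $X$, with $W_j$ in place of $S_{jr}$. The variables $Z_j-e_j$ are martingale differences bounded by $2r$. So \eqref{eq:dec} gives
\[
\|X-X^*\|_1\le Cr/\sqrt m+Cmr^{1-K}\to0.
\]
Hence, with probability tending to $1$, $\Pb(|X^*|\ge\frac14\mid\F_0)$ is at least a positive constant. But $X^*=\sum_{i\le4m}a_id_i$ with deterministic $a_i\in[0,1]$, and therefore $\E((X^*)^2\mid\F_0)\le v_1$. This proves the claim.

\emph{Step 3: choice of scale.}
Let $Y_j$ be the average of $v_1,\dots,v_{2^j}$, and let $\psi(j)=\E\log(1+Y_j)$. By concavity, $\psi$ is nondecreasing. It is also nonnegative and bounded by $\log(1+64mr^2)=o(J)$. If $R\to\infty$ slowly enough, it follows that $\psi(j+R)-\psi(j-R)=o(1)$ uniformly over all but $o(J)$ of the integers $j\in[J,2J-1]$. By Lemma~\ref{lem:reg}, we can choose such a $j$ for which
\[
n=4mr\,2^j\qquad\text{and}\qquad Mn
\]
are both regular. For large $K$ we have $n\le r^{K/2}$.

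Fix $R_0$. Divide $2^{j+R_0}$ consecutive indices into blocks of length $2^{j-R_0}$. Let $Y^{(a)}$ be the averages of $v_i$ over the blocks, and let $\bar Y$ be their mean. The ratios $\tau_a=(1+Y^{(a)})/(1+\bar Y)$ have mean $1$. So the expected average of the nonnegative quantities $\tau_a-1-\log\tau_a$ equals $\psi(j+R_0)-\psi(j-R_0)$, which tends to $0$. Thus each $\tau_a\to1$ in probability.

By Step 2 and Markov's inequality, each $Y^{(a)}\ge c_1/2$ with probability tending to $1$. Hence $Y^{(a)}/\bar Y\to1$ in probability as well.

\emph{Step 4: Brownian motion.}
Define the $\F_0$-measurable variable $A>0$ by
\[
A^2=\max\Bigl(2^{j/2},\ \sum_{-2^j<i\le0}v_i\Bigr).
\]
With probability tending to $1$, the maximum is attained by the sum. By Step 3 and stationarity,
\[
A^{-2}\sum_{1\le i\le s2^j}v_i\to s\qquad\text{in probability, for each }s\ge0.
\]
Also $|D_i|/A\le16mr\,2^{-j/4}\to0$. So the partial sums of $D_i/A$ converge to Brownian motion.

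By \eqref{eq:dec}, for $x\le Mn$ the difference between $S_x$ and the corresponding partial sum of the $D_i$ is at most $6mr+\sum_{i\le Mn/r}|e_i|$. The last sum has mean at most $Mnr^{-K}\to0$, and $mr/A\to0$. Therefore $(S_{\lfloor ns\rfloor}/A)_{s\le M}$ converges to Brownian motion. This contradicts Proposition~\ref{prop:brown}.
\end{proof}

\subsection{Non-summability}

We first rule out the degenerate case of the central limit theorem.

\begin{lemma}\label{lem:cob}
Let $Q$ be a shift-invariant event and let $Z\in L^1(\alpha)$. If $S_x=Z-Z\circ\theta^x$ for all $x\in\Z$, almost surely on $Q$, then $\alpha(Q)=0$.
\end{lemma}

\begin{proof}
Let $X=\lim_n\frac1n\sum_{x=1}^n(S_x-S_{-x})$, where this limit exists. The forward and backward ergodic averages of $Z$ have the same limit, so $X=0$ almost surely on $Q$.

An invariant event agrees almost surely with an event in $\F_{-1}$, and we use this version of $Q$. Inserting a particle at $0$ preserves $Q$ and increases $X$ by $1$. By (P2),
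\[
p\,\alpha(Q,\ X=0,\ \eta_0=0)\le\alpha(Q,\ X=1)=0.
\]
By invariance, every site is occupied almost surely on $Q$. Since $\rho<1$, this is incompatible with $X=0$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:sum}]
Suppose that $\sum_k2^k\Gamma(2^k)<\infty$. Let $V_0,V_1,\dots$ be independent of each other and of $\eta$, with $V_k$ uniform on $[2^k+1,2^{k+1}]$. Put $U_k=V_0+\dots+V_k$. Averaging first over $V_k$ and using \eqref{eq:tower}, we find
\[
\bigl\|\E(\xi_{U_k+i}\mid\F_0)\bigr\|_1\le\Gamma(2^k)\qquad\text{for all }i\ge0.
\]
So the variables $Z^{(k)}=\E(S_{U_k}\mid\F_0)$ satisfy $\|Z^{(k+1)}-Z^{(k)}\|_1\le2^{k+2}\Gamma(2^k)$. They converge in $L^1$ to an $\F_0$-measurable variable $Z$. Moreover,
\[
\E\bigl(\xi_1+Z^{(k)}\circ\theta\mid\F_0\bigr)=Z^{(k)}+\E(\xi_{U_k+1}\mid\F_0),
\]
and the last term tends to $0$ in $L^1$. Write $Z_x=Z\circ\theta^x$. Then $d_x=\xi_x+Z_x-Z_{x-1}$ are stationary, integrable martingale differences, and
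\[
S_n=W_n+Z_0-Z_n,\qquad W_n=d_1+\dots+d_n.
\]

We next show that these differences have finite variance on each ergodic component. The last display gives $\|\E(S_n\mid\F_0)\|_1\le2\|Z\|_1$, and so
\[
\E S_n^2=\sum_{x=1}^n\E\bigl[\xi_x^2+2\xi_x\,\E(S_n-S_x\mid\F_x)\bigr]\le(1+4\|Z\|_1)\,n.
\]
Thus $\|W_n\|_1=O(\sqrt n)$. Burkholder's inequality $\Pb(\sum_{x\le n}d_x^2>a^2)\le C\|W_n\|_1/a$ \cite{Burkholder} shows that $\frac1n\sum_{x\le n}d_x^2$ is tight. By the ergodic theorem, $D:=\E(d_0^2\mid\mathcal I)$ is almost surely finite, where $\mathcal I$ is the invariant $\sigma$-field.

On the invariant event $\{D=0\}$ all $d_x$ vanish. So $D>0$ almost surely, by Lemma~\ref{lem:cob}. Since $D$ has an $\F_0$-measurable version, the ergodic theorem and the martingale invariance principle show that $W_{\lfloor ns\rfloor}/\sqrt{Dn}$ converges to Brownian motion.

It remains to show that $\max_{0\le x\le Mn}|Z_x|/\sqrt n\to0$ in probability. Fix $\varepsilon>0$. With probability tending to $1$, the martingale $W$ varies by less than $\varepsilon\sqrt n$ on every subinterval of $[0,2Mn]$ of length $\varepsilon\sqrt n$. The process $S$ varies by at most $\varepsilon\sqrt n$ on any such interval. So if $|Z_x|>3\varepsilon\sqrt n$ for some $x\le Mn$, then $|Z_y|>\varepsilon\sqrt n$ for at least $\varepsilon\sqrt n$ sites $y\in[0,2Mn]$. The expected number of such sites is
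\[
(2Mn+1)\,\alpha\bigl(|Z|>\varepsilon\sqrt n\bigr)=o(\sqrt n),
\]
because $Z$ is integrable. Markov's inequality gives the required convergence.

Hence $(S_{\lfloor ns\rfloor}/\sqrt{Dn})_{s\le M}$ converges to Brownian motion. By Lemma~\ref{lem:reg}, there are infinitely many powers of two $n$ with both $n$ and $Mn$ regular. This contradicts Proposition~\ref{prop:brown}.
\end{proof}

Together with Proposition~\ref{prop:upper}, this completes the proof of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
Part (1) follows from Proposition~\ref{prop:brown} and Lemma~\ref{lem:reg}.

For (2), suppose that every truncated correlation function decays faster than every power. Put $D=\sum_x\Cov(\eta_0,\eta_x)$, so that $\Var S_n=Dn+O(1)$.

If $D>0$, then every joint cumulant of increments of $S$ over subintervals of $[0,n]$ is $O(n)$. So the finite-dimensional distributions of $S_{\lfloor ns\rfloor}/\sqrt{Dn}$ converge to those of Brownian motion. The bound $\E S_n^4=O(n^2)$ gives tightness. This contradicts (1).

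If $D=0$, then $S_n$ is bounded in $L^2$. Let $Z$ be a weak limit point of $\frac1n\sum_{k\le n}S_k$. Since $S_{k+1}=S_1+S_k\circ\theta$, we get $S_1=Z-Z\circ\theta$. This contradicts Lemma~\ref{lem:cob}.
\end{proof}

\section{Future Directions}\label{sec:future}

If $\Gamma(r)=r^{-\gamma+o(1)}$, then Theorem~\ref{thm:main} places $\gamma$ in $[1/16,1]$. For related one-dimensional sandpiles, simulations suggest that the number of particles in an interval of length $r$ fluctuates on the scale $r^{1/4}$ \cite{GDM,Wiese}. This points to $\gamma=3/4$. We have not proved that $\gamma$ exists, and our argument gives no useful value for the exponent $K$ that works at every distance.

We have also not proved that $\Cov(\eta_0,\eta_r)$ decays polynomially. Proposition~\ref{prop:upper} controls only its average over a block, which leaves room for a periodic modulation. In the other direction, the hyperuniformity conjectured in \cite{LS} would turn Lemma~\ref{lem:cob} into a two-point lower bound. Indeed, if $\Var S_n=o(n)$ and $\sum_r r\,|\Cov(\eta_0,\eta_r)|<\infty$, then $S_n$ is bounded in $L^2$, which we have just seen is impossible.

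Finally, the least action principle and the gluing rule hold in every dimension. Our changes of frame, however, use the fact that a line on $\Z$ can be built one site at a time. A replacement for Proposition~\ref{prop:transfer} would be the first step towards power-law correlations on $\Z^2$ and $\Z^3$.

\end{document}
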